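\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newcommand{\E}{\mathrm{E}_\theta}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{The Complex Plank Problem Beyond Hilbert Space: A Multi-Component Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study when one vector of norm at most one can have magnitude at least $t_j$ under each of a given family of complex linear functionals. In Hilbert space, Ball's theorem gives the condition $\sum t_j^2\le1$. We prove that $\sum t_j^2\le 2/p$ suffices for arbitrary unit functionals on $L_p$, $2<p<\infty$, and that the exponent two is optimal. This determines the growth of the linear polarization constants of $L_p$, and the exact norm condition for a sequence in $L_q$, $1<q<2$, to cluster weakly at zero. Under a peak constraint, we show that the coefficient theorems of de Leeuw--Kahane--Katznelson and of Nazarov for bounded functions need no orthogonality over the complex field. In particular, for arbitrary unitary matrices the condition $\sum t_j^2\le 1/2$ suffices, and the constant $1/2$ is the best possible. A recursion for Taylor coefficients shares the layered structure of multi-component unipolar OFDM.
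\end{abstract}

\section{Introduction}
\subsection{Background, Related Work, and Motivation}

Let $\varphi_1,\varphi_2,\ldots$ be linear functionals on a normed space $X$, and let $t_j\ge0$. The plank problem, which goes back to Tarski and Bang \cite{Bang}, asks for a vector $x$ with
\begin{equation}\label{P}
\|x\|\le1,\qquad |\varphi_j(x)|\ge t_j\quad\text{for all }j.
\end{equation}
In communication terms, one norm-constrained signal must deliver power $t_j^2$ to every receiver $j$.

For unit functionals, Ball proved that $\sum t_j\le1$ suffices in every normed space \cite{Ball91}, and that $\sum t_j^2\le1$ suffices in complex Hilbert space \cite{Ball01}. Short proofs and polynomial versions of the latter result are given in \cite{OM,GKP}. For complex $L_p$ with $p<2$, a change of density reduces the problem to Hilbert space.

For $p>2$ the right exponent has, to our knowledge, remained unknown. With $m$ equal widths, comparison with Hilbert space guarantees only $t_j=m^{-1+1/p}$, whereas the known obstruction is at $m^{-1/2}$. The same gap appears in the estimates for products of functionals in \cite{RS,CPR}. A related question concerns the norms of a sequence that clusters weakly at zero. Kadets \cite{Kadets} answered it in Hilbert space and discussed its relation to cotype. For $\ell_q$ with $1<q<2$, the results we know \cite{Shkarin} stop short of the endpoint exponent two.

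Under a peak constraint, (\ref{P}) is called the coefficient problem. De Leeuw, Kahane, and Katznelson \cite{DKK} solved it for the trigonometric system, and Kislyakov \cite{Kis} for bounded analytic functions. Nazarov \cite{Naz} treated systems that satisfy Bessel's inequality and have $L_1$ norms bounded below, and Lust-Piquard \cite{LP} obtained matrix versions. These results rely on orthogonality or on an upper $\ell_2$ estimate. Over the reals some such hypothesis is necessary (see Sec. VI).

A structure like that of Sec. III appears in the analysis of multi-component unipolar OFDM by Zhou and Zhang \cite{ZZ}, which covers layered schemes such as \cite{LACO}. There a pointwise constraint is met by superimposing clipped components. The distortion of each component falls only on subcarriers of later components, so a new component never harms an earlier one. An unequal power allocation then keeps the total loss bounded.

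We assign one component to each demand in (\ref{P}). For Taylor coefficients the distortion likewise falls only on later components. General functionals have no order that could separate the components, so we give the new component a free carrier phase and measure the other demands logarithmically. Its disturbance then lies on nonzero harmonics of that phase, and does no harm on average.

\begin{table*}[t]
\centering
\caption{Sufficient Conditions for (\ref{P})}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l}
\hline
\textbf{Complex Space}&\textbf{Functionals}&\textbf{Condition}&\textbf{Result}\\\hline
Any normed space&Unit norm&$\sum t_j\le1$&\cite{Ball91}\\
Hilbert space&Unit norm&$\sum t_j^2\le1$&\cite{Ball01}\\
$L_\infty$&Bessel system, $\|a_j\|_1\ge\beta$&$\sum t_j^2\le c\beta^4$&\cite{Naz}\\\hline
$H^\infty$&Taylor coefficients&$\sum t_j^2\le1/2$&Theorem 1 (cf. \cite{Kis})\\
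$L_p$, $2\le p<\infty$&Unit norm&$\sum t_j^2\le2/p$ (optimal exponent)&Theorem 2\\
Matrices, operator norm&Unitary&$\sum t_j^2\le1/2$ (optimal constant)&Theorems 3 and 4\\
$L_\infty$&Unimodular&$\sum t_j^2\le1/2$&Corollary 3\\
$L_\infty$, or matrices&$\|a_j\|_2\le1$, $\|a_j\|_1\ge\beta$&$\sum t_j^2\le\beta^4/8$&Theorem 3, Corollary 3\\\hline
\end{tabular}
\end{table*}

\subsection{Summary of Contributions}

Table I compares our results with earlier ones.
\begin{itemize}
\item For $L_p$ and the Schatten classes with $2<p<\infty$, we solve (\ref{P}) with the optimal exponent. The questions on products of functionals on $L_p$ and on weak cluster points in $L_q$ are settled as corollaries.
\item Under a peak constraint, we remove the orthogonality hypothesis from the complex coefficient problem. For unitary functionals on matrices we find the exact constant.
\item For $H^\infty$, we obtain Kislyakov's theorem with the constant $\sqrt2$ by an explicit recursion.
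\end{itemize}
We do not settle the case of completely arbitrary unit functionals on $L_\infty$, where a logarithmic factor remains. We also do not determine the best constants for $L_p$ or for scalar unimodular functions.

\subsection{Organization and Notation}

Sec. II sets up the method. Sec. III, IV, and V treat ordered subcarriers, the $L_p$ constraint, and the peak constraint, respectively. Sec. VI discusses the limits of the results, and Sec. VII concludes.

Scalars are complex unless stated otherwise. We write $T^2=\sum t_j^2$ and $(u)_+=\max(u,0)$, and $\E$ is the average over a uniform phase $\theta$. For $n\times n$ matrices, $\tau=n^{-1}\tr$, $\|a\|_p=\tau(|a|^p)^{1/p}$, and $\|a\|$ is the operator norm. The divided difference of $g$ is $g^{[1]}(u,v)=(g(u)-g(v))/(u-v)$, with $g^{[1]}(u,u)=g'(u)$.

\section{Preliminaries}

In every space below, the unit ball is weakly or weak$^*$ compact and the functionals are continuous in that topology. The sets $\{x:|\varphi_j(x)|\ge s\}$ are closed. It therefore suffices to treat finitely many functionals with $t_j>0$, to assume strict inequality in the condition on $T$, and to solve (\ref{P}) with an arbitrarily small error. We use these reductions freely.

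For $t>0$ and $c\in\mathbb C$, define
\begin{equation}
\psi_t(c)=\begin{cases}|c|^2-t^2,&|c|\le t,\\ t^2\log(|c|^2/t^2),&|c|\ge t,\end{cases}
\end{equation}
and let
\begin{equation}
U(x)=\sum_j\psi_{t_j}(\varphi_j(x)).
\end{equation}
The weight $t_j^2$ is the power allocated to demand $j$. The next lemma bounds the total cost of this allocation and the benefit of one more component.

\emph{Lemma 1}: For every $x$,
\begin{equation}\label{flux}
\frac{d}{d\rho}U(\rho x)\Big|_{\rho=1}\le2T^2.
\end{equation}
If $|\varphi_k(x)|<t_k$, then for every $y$ and all sufficiently small $\epsilon>0$,
\begin{equation}\label{gain}
\E\,U(x+\epsilon e^{i\theta}y)\ge U(x)+\epsilon^2|\varphi_k(y)|^2.
\end{equation}

\begin{IEEEproof}
The function $\psi_t$ is $C^1$, and the derivative of $\psi_t(\rho c)$ at $\rho=1$ is $2\min(|c|^2,t^2)$. This gives (\ref{flux}). It also shows that $\psi_t$ is a convex nondecreasing function of $\log|c|$, hence subharmonic. Therefore
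\[
\E\,\psi_t(c+\epsilon e^{i\theta}d)\ge\psi_t(c)
\]
for all $c,d$. If $|c|+\epsilon|d|\le t$, the left side equals $\psi_t(c)+\epsilon^2|d|^2$. We use this equality for $j=k$ and the inequality for $j\ne k$.
\end{IEEEproof}

\emph{Note}: Maximizing a weighted product of the $|\varphi_j|$ and applying the maximum principle is the method of Ortega-Moreno \cite{OM} in Hilbert space. Here the logarithm is replaced by a quadratic inside the forbidden disc. This makes the argument local, so that it can be combined with a cost whose curvature varies from point to point.

\section{Ordered Subcarriers}

We first consider Taylor coefficients, where, as in \cite{ZZ}, each component distorts only later ones. The limiter is the one in Schur's algorithm \cite{Schur}, which Fournier \cite{Fournier} applied to the interpolation of lacunary coefficients.

\emph{Theorem 1}: If $\sum_{k\ge0}t_k^2\le1/2$, there is an analytic function $f$ on the unit disc with $|f|\le1$ and $|\hat f(k)|\ge t_k$ for all $k\ge0$.

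\begin{IEEEproof}
It suffices to treat $0\le k\le n$. For $|\alpha|<1$, the map $M_\alpha(w)=(\alpha+w)/(1+\bar\alpha w)$ preserves the closed disc, and
\begin{equation}\label{mob}
M_\alpha(w)-M_\alpha(w')=\frac{(1-|\alpha|^2)(w-w')}{(1+\bar\alpha w)(1+\bar\alpha w')}.
\end{equation}
Set $f_{n+1}=0$ and $f_k(z)=M_{\alpha_k}(zf_{k+1}(z))$, so that $|f_0|\le1$.

Let $g_k$ be the function obtained in place of $f_0$ when $f_k$ is replaced by zero. It depends only on $\alpha_0,\ldots,\alpha_{k-1}$. Applying (\ref{mob}) $k$ times gives
\[
f_0-g_k=\rho_kz^kf_k(z)(1+O(z)),\quad \rho_k=\prod_{j<k}(1-|\alpha_j|^2).
\]
Hence $\hat f_0(k)=\rho_k\alpha_k+D_k$, where the distortion $D_k=\hat g_k(k)$ comes from earlier components only.

We choose the $\alpha_k$ successively, with modulus $t_k/\rho_k$ and with the argument of $D_k$ (any argument if $D_k=0$). Then $|\hat f_0(k)|=t_k+|D_k|$. To see that this choice is admissible, suppose that $\rho_k>0$ and $\rho_k^2\ge1-2\sum_{j<k}t_j^2$, as is true for $k=0$. Then $\rho_k^2\ge2t_k^2$, so $|\alpha_k|^2\le1/2$ and $\rho_{k+1}>0$. Moreover,
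\[
\rho_{k+1}^2=\rho_k^2(1-|\alpha_k|^2)^2\ge\rho_k^2-2t_k^2,
\]
which completes the induction.
\end{IEEEproof}

\section{The $L_p$ Constraint}

We now allow arbitrary functionals, with Lemma 1 taking the place of the order of the subcarriers.

\emph{Theorem 2}: Let $X$ be a reflexive complex Banach space such that, for every $x$ and every unit vector $y$,
\begin{equation}\label{smooth}
\E\|x+\epsilon e^{i\theta}y\|^2\le\|x\|^2+K\epsilon^2+o(\epsilon^2).
\end{equation}
If $\|\varphi_j\|=1$ and $T^2\le1/K$, then (\ref{P}) has a solution. For $2\le p<\infty$, one may take $K=p/2$ in $L_p$ and $K=p-1$ in the Schatten class $S_p$.

\begin{IEEEproof}
Assume that $\kappa=1/T^2>K$, and let
\[
J(x)=\kappa U(x)-\|x\|^2.
\]
The function $U$ is weakly continuous and grows at most logarithmically, so $J$ attains its maximum at some $x$. The derivative of $J(\rho x)$ vanishes at $\rho=1$. By (\ref{flux}), this gives $\|x\|^2\le\kappa T^2=1$.

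Suppose that $|\varphi_k(x)|<t_k$. Choose a unit vector $y$ with $\varphi_k(y)=1$. By (\ref{gain}) and (\ref{smooth}),
\[
\E\,J(x+\epsilon e^{i\theta}y)\ge J(x)+(\kappa-K)\epsilon^2+o(\epsilon^2).
\]
This contradicts maximality, so $x$ solves (\ref{P}).

We next verify (\ref{smooth}) in $L_p$. For scalars $u,v$, the function $\lambda\mapsto|u+\lambda v|^p$ is $C^2$, with Laplacian $p^2|u|^{p-2}|v|^2$ at zero. For $|\lambda|\le1$ its second derivatives are at most $p(p-1)(|u|+|v|)^{p-2}|v|^2$. Dominated convergence and H\"older's inequality therefore give
\[
\E\|x+\epsilon e^{i\theta}y\|_p^p\le\|x\|_p^p+\frac{p^2}{4}\|x\|_p^{p-2}\epsilon^2+o(\epsilon^2).
\]
For $x\ne0$, concavity of $s\mapsto s^{2/p}$ yields (\ref{smooth}) with $K=p/2$. The case $x=0$ is immediate.

In $S_p$, $p\ge2$, the inequality of Ball, Carlen, and Lieb \cite{BCL} gives
\[
\tfrac12\big(\|x+y\|^2+\|x-y\|^2\big)\le\|x\|^2+(p-1)\|y\|^2.
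\]
Replacing $y$ by $\epsilon e^{i\theta}y$ and averaging proves (\ref{smooth}).
\end{IEEEproof}

\emph{Note}: For $p=2$ this is Ball's theorem with its sharp constant. The exponent two is optimal for every $p\ge2$. Indeed, the Rademacher functions $r_j$ define unit functionals on $L_p[0,1]$, and
\begin{equation}\label{bessel}
\sum_j|\langle x,r_j\rangle|^2\le\|x\|_2^2\le\|x\|_p^2.
\end{equation}

The linear polarization constant $c_m(X)$ is the least $C$ such that
\[
\prod_{j=1}^m\|\varphi_j\|\le C\sup_{\|x\|\le1}\prod_{j=1}^m|\varphi_j(x)|
\]
for all functionals $\varphi_j$. For $L_p$ with $p>2$, the upper bound in \cite{RS} is $m^{m(1-1/p)}$.

\emph{Corollary 1}: For $2\le p<\infty$,
\begin{equation}
\sqrt m\le c_m(L_p[0,1])^{1/m}\le\sqrt{pm/2}.
\end{equation}

\begin{IEEEproof}
For the upper bound, take $t_j^2=2/(pm)$ in Theorem 2. The lower bound follows from (\ref{bessel}) and the arithmetic--geometric mean inequality.
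\end{IEEEproof}

\emph{Corollary 2}: Let $1<q\le2$ and $s_j>0$. Real or complex $L_q[0,1]$ contains a sequence with $\|v_j\|_q=s_j$ that has zero as a weak cluster point if and only if $\sum s_j^{-2}=\infty$.

\begin{IEEEproof}
Let $p=q/(q-1)$. Suppose that $\sum s_j^{-2}<\infty$. Apply Theorem 2 to the functionals $v_j/s_j$ on complex $L_p$, with $t_j=c/s_j$ and $c>0$ small. We obtain $x$ with $|\langle x,v_j\rangle|\ge c$ for all $j$, so zero is not a weak cluster point. In the real case we use the two functionals $\mathrm{Re}\,x$ and $\mathrm{Im}\,x$.

Conversely, suppose that $\sum s_j^{-2}=\infty$, and take $v_j=s_jr_j$. For $x_1,\ldots,x_k\in L_p$, the sequence $e_j=\sum_i|\langle x_i,r_j\rangle|^2$ is summable by (\ref{bessel}). Hence $\liminf s_j^2e_j=0$, and every weak neighborhood of zero contains infinitely many $v_j$.
\end{IEEEproof}

\section{The Peak Constraint}

The constant in Theorem 2 vanishes as $p\to\infty$. For a peak constraint we replace $\|x\|^2$ by a cost that acts as a soft limiter, and we shape the new component according to the headroom that remains.

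\emph{Theorem 3}: Let $a_j$ be $n\times n$ matrices. Suppose that either
\begin{itemize}
\item[(a)] every $a_j$ is unitary and $T^2\le1/2$, or
\item[(b)] $\|a_j\|_2\le1$ and $\|a_j\|_1\ge\beta>0$ for every $j$, and $T^2\le\beta^4/8$.
\end{itemize}
Then there is a matrix $x$ with $\|x\|\le1$ and $|\tau(a_j^*x)|\ge t_j$ for all $j$.

\begin{IEEEproof}
We prove both cases together, assuming strict inequality in the condition on $T$. Fix $\eta>0$ and let
\begin{equation}
\chi(q)=1-(1-q)_+^2+\frac{\eta q}{1+q},\qquad q\ge0.
\end{equation}
This is a $C^1$ bijection onto $[0,1+\eta)$, with $\chi'(q)>2(1-q)_+$. Let $q(y)$ be its inverse, and put
\[
F(y)=\int_0^y\frac{q(v)}{v}\,dv.
\]
The function $q$ extends analytically across zero with $q(0)=0$. Thus $F$ is $C^2$ on an open interval containing $[0,1+\eta)$. Near the right endpoint $q(y)=\eta/(1+\eta-y)-1$, so $F$ tends to infinity there.

Let $\varphi_j(x)=\tau(a_j^*x)$. For a parameter $\kappa>0$, define
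\[
J(x)=\kappa U(x)-\tau F(x^*x),\qquad\|x\|^2<1+\eta.
\]
Since $U$ is bounded on this ball and $F\ge0$ blows up at $1+\eta$, the maximum of $J$ is attained at some interior point $x$. Multiplying $x$ and all $a_j$ by the same unitaries on the left and on the right changes neither the hypotheses nor $J$. We may therefore assume that $x$ is diagonal, with entries $\sqrt{y_i}\ge0$. Write $q_i=q(y_i)$.

The derivative of $\tau F(\rho^2x^*x)$ at $\rho=1$ is $2n^{-1}\sum q_i$. Stationarity and (\ref{flux}) give
\begin{equation}\label{budget}
\bar q:=\frac1n\sum_iq_i\le\kappa T^2.
\end{equation}

Define the headroom $w_{il}=\chi^{[1]}(q_i,q_l)>0$. It is the mean of $\chi'$ between $q_i$ and $q_l$. By convexity of $(1-q)_+$,
\begin{equation}\label{head}
w_{il}\ge2\Big(1-\frac{q_i+q_l}{2}\Big)_+.
\end{equation}
For every matrix $\delta$, the Appendix shows that $x_\theta=x+\epsilon e^{i\theta}\delta$ satisfies
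\begin{equation}\label{cost}
\E\,\tau F(x_\theta^*x_\theta)=\tau F(x^*x)+\frac{\epsilon^2}{n}\sum_{i,l}\frac{|\delta_{il}|^2}{w_{il}}+o(\epsilon^2).
\end{equation}

Suppose that $|\varphi_k(x)|<t_k$, and write $a=a_k$. Choose the new component as $\delta_{il}=w_{il}a_{il}$, and let
\[
D=\frac1n\sum_{i,l}w_{il}|a_{il}|^2>0.
\]
Then $\varphi_k(\delta)=D$, and the second term on the right of (\ref{cost}) is $\epsilon^2D$. By (\ref{gain}),
\[
\E\,J(x_\theta)\ge J(x)+\epsilon^2(\kappa D^2-D)+o(\epsilon^2).
\]
Maximality therefore implies
\begin{equation}\label{contra}
\kappa D\le1.
\end{equation}

In case (a), take $\kappa=1/(2T^2)$, so that $\bar q\le1/2$. Every row and column of $(|a_{il}|^2)$ sums to one. Hence (\ref{head}) gives $D\ge2-2\bar q\ge1$. Since $\kappa>1$, this contradicts (\ref{contra}).

In case (b), take $\kappa=\beta^2/(4T^2)$, so that $\bar q\le\beta^2/4$. Put $h_{il}=\min(1,(q_i+q_l)/2)$. Then
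\[
(1-h_{il})^2\le w_{il}/2,\qquad h_{il}^2\le(q_i+q_l)/2.
\]
Let $v$ be a unitary with $\tau(v^*a)=\|a\|_1$. Applying the Cauchy--Schwarz inequality to each of the two sums below,
\begin{align*}
\beta&\le\frac1n\sum_{i,l}|v_{il}||a_{il}|(1-h_{il})+\frac1n\sum_{i,l}|v_{il}||a_{il}|h_{il}\\
&\le\sqrt{D/2}+\|a\|_2\sqrt{\bar q}\le\sqrt{D/2}+\beta/2.
\end{align*}
Thus $D\ge\beta^2/2$ and $\kappa D\ge\beta^4/(8T^2)>1$, which again contradicts (\ref{contra}).

In both cases $x$ meets every demand and $\|x\|^2<1+\eta$. Letting $\eta\to0$ completes the proof.
\end{IEEEproof}

\emph{Note}: The maximizer satisfies $xF'(x^*x)=\kappa\sum_jb_ja_j$ with $|b_j|\le t_j$. It is thus a superposition of one component per demand, passed through a soft limiter. Nazarov \cite{Naz} also obtains his function by soft limiting a superposition, and bounds that superposition by Bessel's inequality. Here (\ref{budget}) takes over that role.

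\emph{Corollary 3}: Let $a_j$ be countably many functions on a probability space $(\Omega,\mu)$. Suppose that either $|a_j|=1$ almost everywhere and $T^2\le1/2$, or $\|a_j\|_2\le1$, $\|a_j\|_1\ge\beta>0$, and $T^2\le\beta^4/8$. Then there is $f$ with $\|f\|_\infty\le1$ and $|\int f\bar a_j\,d\mu|\ge t_j$ for all $j$.

\begin{IEEEproof}
By Sec. II, we may take finitely many $j$ and allow small errors. Approximate the $a_j$ in $L_2$ by simple functions on a common finite partition, keeping them unimodular in the first case. Let the cells have masses $\mu_r>0$, and choose positive integers $n_r$ with sum $n$ such that $n_r/n$ is close to $\mu_r$.

Form diagonal matrices in which the value on cell $r$ is repeated $n_r$ times. They satisfy the hypotheses of Theorem 3, in the second case after an arbitrarily small rescaling and change of $\beta$. Let $x$ be the resulting contraction, and let $f$ equal, on cell $r$, the mean of the corresponding $n_r$ diagonal entries of $x$. Then $|f|\le1$, and $\int f\bar a_j\,d\mu$ is arbitrarily close to $\tau(a_j^*x)$.
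\end{IEEEproof}

For example, let $\lambda_j$ be any real numbers, not necessarily separated. Some function bounded by $\sqrt2\,T$ and supported on $[0,1]$ has a Fourier transform of modulus at least $t_j$ at every $\lambda_j$.

The converse uses the Clifford matrix construction of Bri\"et, Regev, and Saket \cite{BRS}, which they introduced for the noncommutative Grothendieck problem.

\emph{Theorem 4}: For every $m$ there are unitary matrices $a_1,\ldots,a_m$ such that every contraction $x$ satisfies
\begin{equation}\label{conv}
m\min_j|\tau(a_j^*x)|^2\le\frac12+\frac1{2\sqrt m}.
\end{equation}
Hence the constant $1/2$ in Theorem 3(a) cannot be increased.

\begin{IEEEproof}
Let $C_1,\ldots,C_m$ be pairwise anticommuting Hermitian unitaries. For $v\in\mathbb C^m$, put $C=\sum v_jC_j$, $N=\sum|v_j|^2$, and $Q=\sum v_j^2$. Then $C^2=QI$ and $C^*C+CC^*=2NI$. It follows that $H=C^*C$ satisfies
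\[
H(2NI-H)=|Q|^2I,\qquad\tau(H)=N.
\]
The eigenvalues of $H$ are therefore the roots $h_\pm$ of $h(2N-h)=|Q|^2$, and they have equal multiplicity when distinct. Consequently,
\begin{equation}\label{cliff}
\|C\|_1=\frac{\sqrt{h_+}+\sqrt{h_-}}2=\sqrt{\frac{N+|Q|}2}.
\end{equation}

Let $a_j=\bigoplus_\omega\omega_jC_j$, where $\omega$ runs over $\{1,i\}^m$. If $|b_j|=1$, the block of $\sum b_ja_j$ indexed by $\omega$ has $N=m$ and $Q=\sum\omega_j^2b_j^2$. For uniform $\omega$, the $\omega_j^2$ are independent signs, so the mean of $|Q|$ is at most $\sqrt m$. By (\ref{cliff}) and concavity,
\[
\Big\|\sum_jb_ja_j\Big\|_1\le\sqrt{\frac{m+\sqrt m}2}.
\]
When $b_j$ is the phase of $\tau(a_j^*x)$, the left side is at least $\sum_j|\tau(a_j^*x)|$. This proves (\ref{conv}).
\end{IEEEproof}

\section{Discussions}

\subsection{The Scalar Constant}

Let $a_1,\ldots,a_m$ be independent and uniform on the unit circle. For $|b_j|=1$, the central limit theorem gives $\|\sum b_ja_j\|_1=(\sqrt\pi/2+o(1))\sqrt m$. Arguing as in Theorem 4, the best constant for unimodular functions in Corollary 3 lies in $[1/2,\pi/4]$. The two ends differ by $1.96$ dB.

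\subsection{The Role of Complex Scalars}

Over the reals, Corollary 3 fails for every positive constant. On the circle with normalized measure, let $a_s(\omega)=\operatorname{sgn}\cos(\omega-s)$. For real $f$ with $|f|\le1$, the function $c(s)=\int fa_s$ has Lipschitz constant at most $2/\pi$ and satisfies $c(s+\pi)=-c(s)$. It has a zero, so $|c(\pi j/m)|\le1/m$ for some $0\le j<m$. The demands $t_j=2/m$ are thus infeasible, although $T^2=4/m$.

\subsection{Arbitrary Functionals Under a Peak Constraint}

Let $\varphi_j$ be arbitrary unit functionals on $\ell_\infty^d$, $d\ge3$. As functionals on $\ell_p^d$ they have norm at least $d^{-1/p}$, and $\|x\|_\infty\le\|x\|_p$. Theorem 2 with $p=2\ln d$ therefore solves (\ref{P}) whenever
\[
T^2\le\frac1{e\ln d}.
\]
We do not know whether $\ln d$ can be removed. The proof of Theorem 3 controls only the average headroom, and a very sparse functional may be supported where no headroom is left.

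\section{Concluding Remarks}

We have shown that the square-sum condition of the complex plank theorem extends, with the optimal exponent, to $L_p$ and $S_p$ for $2<p<\infty$. Under a peak constraint it holds without orthogonality, and for unitary functionals the exact loss relative to Hilbert space is a factor of two in power. All the constructions add components that do no harm to the other demands, either exactly or on average over a phase. The main remaining questions are the dimension-free statement in Sec. VI-C and the best scalar constant.

\appendix[Proof of (\ref{cost})]

We use the Daleckii--Krein formula \cite[Theorem V.3.3]{Bhatia}. If $g$ is $C^1$ on an open interval containing the entries of $H=\operatorname{diag}(y_i)$, then the matrix function $g$ is differentiable at $H$. Its derivative in a Hermitian direction $E$ has entries $g^{[1]}(y_i,y_l)E_{il}$.

Apply this to $g=F'$, and integrate $\frac d{ds}\tr F(H+sE)=\tr(g(H+sE)E)$ over $0\le s\le1$. We obtain
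\begin{align*}
\tr F(H+E)={}&\tr F(H)+\sum_lg(y_l)E_{ll}\\
&+\frac12\sum_{i,l}g^{[1]}(y_i,y_l)|E_{il}|^2+o(\|E\|^2).
\end{align*}
Take $H=x^*x$ and $E=\epsilon e^{i\theta}x^*\delta+\epsilon e^{-i\theta}\delta^*x+\epsilon^2\delta^*\delta$. Then
\begin{align*}
\E\,E_{ll}&=\epsilon^2\sum_i|\delta_{il}|^2,\\
\E|E_{il}|^2&=\epsilon^2\big(y_i|\delta_{il}|^2+y_l|\delta_{li}|^2\big)+O(\epsilon^3).
\end{align*}
Since $g^{[1]}$ is symmetric and $yg(y)=q(y)$, the coefficient of $\epsilon^2|\delta_{il}|^2$ is
\[
g(y_l)+y_ig^{[1]}(y_i,y_l)=q^{[1]}(y_i,y_l)=\frac1{\chi^{[1]}(q_i,q_l)}.
\]
Dividing by $n$ gives (\ref{cost}).

\end{document}
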